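# Well-quasi-ordering, self-minors and ubiquity of countable graphs are equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three statements are equivalent: Thomas's conjecture that the countable graphs are well-quasi-ordered under minors, Seymour's self-minor conjecture, and the ubiquity of all countable connected graphs. Likewise, Andreae's ubiquity conjecture is equivalent to the well-quasi-ordering of the countable locally finite graphs. Each of these conjectures therefore implies that the finite graphs are better-quasi-ordered. Unconditionally, we prove Andreae's conjecture for all graphs with finitely many ends.

## 1. Introduction

Write $H\le G$ if $H$ is a minor of $G$. A graph $H$ is *ubiquitous* if every graph that contains $n$ disjoint $H$-minors for each $n\in\mathbb N$ contains infinitely many disjoint $H$-minors. The following three conjectures are central to the minor theory of infinite graphs.

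* **Thomas [20].** The countable graphs are well-quasi-ordered (wqo) by $\le$.
* **Seymour** (see [9]). Every countably infinite graph is a proper minor of itself.
* **Andreae [3].** Every connected locally finite graph is ubiquitous.

### Previous results

Thomas [20] proved his conjecture for graphs of bounded tree-width, using linked tree-decompositions. Albrechtsen, Jacobs, Knappe and Pitz [1], and Albrechtsen, Pitz and Schaut [2], recently constructed such decompositions without any bound on the width.

Georgakopoulos [10] proved Seymour's conjecture for rayless graphs. He also showed that the countable rayless graphs are wqo if and only if the finite graphs are better-quasi-ordered (bqo). The latter is a well-known open problem. Seymour's conjecture implies the graph minor theorem, and it fails for uncountable graphs [14, 16].

Andreae [4] proved his conjecture for graphs of bounded tree-width whose blocks are finite. Bowler, Elbracht, Erde, Gollin, Heuer, Pitz and Teegen proved it for graphs with nowhere-linear end structure [6] and for graphs with an extensive tree-decomposition [7]. The latter include the graphs of bounded tree-width, and those with finitely many ends, all of finite degree. Carmesin [8] showed that connectedness is necessary.

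### New results

**Theorem 1.** *Let $\mathcal K$ be the class of countable graphs or the class of countable locally finite graphs. The following are equivalent.*

1. *$\mathcal K$ is wqo.*
2. *$\mathcal K$ is bqo.*
3. *$\mathcal K$ has no infinite antichain.*
4. *Every connected graph in $\mathcal K$ is ubiquitous.*

*For the class of all countable graphs they are also equivalent to:*

5. *Every countably infinite graph is a proper minor of itself.*

So the conjectures of Thomas and Seymour are equivalent, and they imply Andreae's. We do not decide whether they are true. The proof does give the following unconditional result, which was open even for one-ended graphs.

**Theorem 2.** *Every connected locally finite graph with finitely many ends is ubiquitous.*

The next case already contains the bqo problem.

**Theorem 3.** *If every connected locally finite graph with countably many ends, all of finite degree, is ubiquitous, then the finite graphs are bqo.*

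### Sources of ideas

Separators linked to an end, and their uncrossing with well-linked regions, come from [1, 2]. Our use of maximal well-linked edge sets follows Korhonen [13]. Concentrating the copies of a graph at one end, and moving between families of rays, are ideas of [5, 6, 7]. Coding iterated sets by graphs is done in [10], and turning antichains into graphs without self-minors in [14, 16]. Planar blocking as an obstacle to ubiquity appears in [8].

## 2. Preliminaries

We follow [9]. "Almost all" means all but finitely many. A *model* of $H$ in $G$ is a family of disjoint connected branch sets witnessing $H\le G$. A graph is a *proper minor of itself* if it has a model in itself that is not an automorphism.

A *marked graph* is a pair $(G,R)$ with $R\subseteq V(G)$. We write $(G,R)\le(G',R')$ if there is a model in which the branch set of each vertex of $R$ meets $R'$.

To *hang* a connected graph on a vertex is to join that vertex by one edge to a new copy of the graph. We use two elementary facts.

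* **(B1)** A model of a 2-connected graph has a *host*: a block whose intersections with the branch sets again form a model.
* **(B2)** Let $W$ arise from $W_0$ by hanging graphs on vertices. If all branch sets of a model in $W$ meet $W_0$, then their intersections with $W_0$ form a model. A branch set that also meets a hung graph contains the vertex on which it hangs.

For a quasi-order $Q$, let $\mathcal H(Q)$ be the closure of $Q$ under forming non-empty countable sets. Extend the order as follows. For $q\in Q$ and a set $Y$, put $q\le Y$ if $q$ is below some member of $Y$. For sets $X,Y$, put $X\le Y$ if each member of $X$ is below some member of $Y$. Every set is then above its members.

We quote the following results. The Two Paths Theorem is stated in Section 5.

* **(Q1)** The finite marked graphs are wqo [19, 1.7].
* **(Q2)** $Q$ is bqo if and only if $\mathcal H(Q)$ is wqo [17, Theorem 3.45]. The countable sequences over a bqo are bqo [15].
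* **(Q3)** The well-founded subtrees of $\mathbb N^{<\mathbb N}$ do not form an analytic set [12].
* **(Q4)** (Halin; see [9, §8.2].) An end with arbitrarily many disjoint rays contains disjoint rays $W_1,W_2,\dots$ such that each $W_i$ is joined to $W_{i+1}$ by infinitely many disjoint paths avoiding the other $W_j$. We call these paths *rungs*.

## 3. Coding

Fix a countable graph $U$ with no $K_{\aleph_0}$ minor. Call a countable graph *small* if each of its components is planar or a minor of $U$.

**Lemma 3.1.** *There are 2-connected locally finite graphs $M=M_1,M_2,\dots$, none of them small, such that $M_i$ contains $i$ but not $i+1$ disjoint models of $M$. Each has countably many ends, all of finite degree.*

*Proof.* For a tree $\tau\subseteq\mathbb N^{<\mathbb N}$, consider the binary tree of all finite initial segments of the words
$$0^{n_1}1\cdots0^{n_k}1\,000\cdots,\qquad (n_1,\dots,n_k)\in\tau .$$
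Replace each node containing $k$ ones by a clique of size $k+2$, and join adjacent cliques completely. Call the result $L_\tau$.

The set of all $\tau$ such that $L_\tau-S$ is small for some finite $S$ is analytic. It contains no ill-founded $\tau$, since an infinite branch of $\tau$ gives a $K_{\aleph_0}$ minor. By (Q3), it misses some well-founded $\tau$. The ends of this $L_\tau$ correspond to the sequences $s\in\tau$, and the end of $s$ has degree $|s|+2$.

Call an end *heavy* if, for every finite set $S$, the component in which it lives after deleting $S$ is not small. By compactness, $L_\tau$ has a heavy end. Choose $s=(n_1,\dots,n_k)$ heavy with no heavy proper extension. Let $M$ be the part of $L_\tau$ from the node $0^{n_1}1\cdots0^{n_k}1$ upwards. It is 2-connected and has exactly one heavy end, of degree $k+2$.

For $i\ge2$, obtain $M_i$ by joining $i$ copies of $M$ in a cycle by independent edges. It has exactly $i$ heavy ends, each of degree $k+2$. A model of $M$ in $M_i$ takes $k+2$ disjoint rays of the heavy end to disjoint rays of a single end. That end is heavy, because minors of small graphs are small. So disjoint models use distinct heavy ends. ∎

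Obtain $(G,R)^\bullet$ from $G$ by hanging three copies of $M$ on every vertex and one copy of $M_2$ on every vertex of $R$. Put $G^\bullet=(G,\emptyset)^\bullet$.

**Lemma 3.2.** *If $G'$ is small and $(G,R)^\bullet\le(G',R')^\bullet$, then $(G,R)\le(G',R')$.*

*Proof.* For $v\in G$, let $\beta(v)$ be the union of the branch sets of $v$ and of the graphs hung on $v$. The hosts of these graphs are hung graphs, and none of them hosts three copies of $M$. So $\beta(v)$ meets two hung graphs, and hence meets $G'$. If $v\in R$, then $\beta(v)$ meets a hung $M_2$, since $M_2\not\le M$. Now apply (B2). ∎

**Corollary 3.3.** *If $\mathcal K$ is wqo, then so are the marked graphs in $\mathcal K$ with no $K_{\aleph_0}$ minor. For countable graphs, (1) implies (5).*

*Proof.* Given a sequence of such marked graphs, apply Lemma 3.2 with $U$ their disjoint union.

Now let $V(G)=\{v_1,v_2,\dots\}$. If $K_{\aleph_0}\le G$, then $G\le G-v_1$. Otherwise put $R_m=\{v_m,v_{m+1},\dots\}$. There are $m<n$ with $(G,R_m)\le(G,R_n)$, and no automorphism maps $R_m$ into $R_n$. ∎

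An *$i$-spine* consists of vertices $s_1,s_2,\dots$, its *joints*, and disjoint copies of $M_i$, its *links*. The $k$th link has one vertex joined to $s_k$ and a different vertex joined to $s_{k+1}$. Let $\mathrm{Sp}_i(Y_1,Y_2,\dots)$ be an $i$-spine with $Y_k$ hung on $s_k$.

**Lemma 3.4.** *Let $W$ be a graph with some designated spines. Assume that:*

* *each block that is not small is either a link of one of these spines or a copy of $M$ with only one cutvertex;*
* *a tail of each spine carries nothing but one hung graph on each joint;*
* *each ray of the block tree through infinitely many links eventually follows one spine.*

*Then every model of $\mathrm{Sp}_i(Y_1,Y_2,\dots)$ in $W$ contains almost all joints of some $j$-spine with $j\ge i$. Moreover, almost every $Y_k$ is a minor of a link of that spine or of a graph hung on it.*

*Proof.* Each block hosts only finitely many links of the source. So we can choose infinitely many source links, in order, with distinct hosts $N_1,N_2,\dots$.

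The parts of the source spine before and after the $k$th chosen link attach to different vertices of it. They give disjoint connected sets joining $N_k$ to the earlier hosts and to the later hosts, respectively. Thus $N_k$ separates the earlier from the later hosts in the block tree. Hence the hosts lie on a ray of that tree, and almost all are links of one $j$-spine. Since $M_i\le M_j$, we have $j\ge i$.

The image of the source spine is connected, so it contains all joints of this spine from some joint $s$ on. For large $k$, the image of the source from $s_k$ on avoids $s$, and so lies beyond $s$. The image of $Y_k$ avoids all joints there. It therefore lies in one link or in one hung graph. ∎

**Proposition 3.5.** *If $\mathcal K$ is not bqo, there are connected graphs $\Gamma_1,\Gamma_2,\ldots\in\mathcal K$, each with a designated spine, with the following property. Let $W$ arise from a countable planar graph by hanging graphs $\Gamma_j$ on vertices. Then every model of $\Gamma_i$ in $W$ contains almost all joints of some hung copy of $\Gamma_i$.*

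*If the finite graphs are not bqo, the $\Gamma_i$ can be chosen locally finite with countably many ends, all of finite degree.*

*Proof.* Graphs are sequences of components, and a graph with a $K_{\aleph_0}$ minor is above every countable graph. So by (Q2), the class $Q$ of connected $K_{\aleph_0}$-minor-free members of $\mathcal K$ is not bqo. Take $X_1,X_2,\ldots\in\mathcal H(Q)$ with $X_i\not\le X_j$ for $i<j$. Let $U$ be the disjoint union of the countably many graphs involved.

For such a graph $q$, put $E(q)=\mathrm{Sp}_2(q^\bullet,q^\bullet,\dots)$. For a set $X$, put $E(X)=\mathrm{Sp}_1(E(Y_1),E(Y_2),\dots)$, where $Y_1,Y_2,\dots$ lists every member of $X$ infinitely often. Since membership is well-founded, $E(X)$ satisfies the hypothesis of Lemma 3.4.

We show by induction on $X$ that $E(X)\le E(X')$ implies $X\le X'$. Lemma 3.4 gives the outer spine of some $E(X'')$, where $X''$ is $X'$ or an iterated member of it. It suffices to show $X\le X''$.

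* Suppose $X$ is a graph. Then this is a 2-spine, so $X''$ is a graph. No link contains three disjoint copies of $M$, so $X^\bullet\le X''^\bullet$. Lemma 3.2 gives $X\le X''$.
* Suppose $X$ is a set, and let $Y\in X$. Then $E(Y)$ is not a minor of a link. By Lemma 3.4, it is not a minor of any $q^\bullet$ either. So $X''$ is a set and $E(Y)\le E(Y')$ for some $Y'\in X''$. The induction hypothesis applies.

Thus the infinite connected graphs $F_i=E(X_i)$ satisfy $F_i\not\le F_j$ for $i<j$. Now start afresh with $U$ the disjoint union of the $F_i$, and with new graphs $M_i$. Put
$$\Gamma_i=\mathrm{Sp}_i(F_i^\bullet,F_i^\bullet,\dots).$$

By Lemma 3.4, a model of $\Gamma_i$ in $W$ contains almost all joints of a hung $\Gamma_j$ with $j\ge i$. Since $F_i^\bullet$ contains infinitely many disjoint copies of $M$, it is not a minor of a link. So $F_i^\bullet\le F_j^\bullet$. Then $F_i\le F_j$, and hence $j=i$.

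For the last assertion, let $Q$ be the class of finite connected graphs. Then every ray of $\Gamma_i$ eventually stays in one block or follows one of countably many spines. ∎

The $\Gamma_i$ form an antichain. So (3) implies (2), and (1), (2), (3) are equivalent.

**Proof that (5) implies (3).** Suppose (3) fails, and add a universal vertex to each $\Gamma_i$. This gives an infinite antichain of 2-connected graphs, because adding a universal vertex to two graphs does not change whether one is a minor of the other (see [10]).

Glue distinct members of this antichain into a tree of blocks in which every vertex lies in exactly two blocks. In a model of the resulting graph in itself, every block is its own host. So the branch set of each vertex $v$ meets both blocks at $v$, and hence contains $v$. The model is therefore the identity. ∎

## 4. Ubiquity implies better-quasi-ordering

For graphs with coloured vertices, a *coloured model* is a model in which the branch set of each vertex contains a vertex of the same colour.

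**Proposition 4.1.** *There are coloured locally finite planar graphs $H$ and $G$ such that $G$ contains $n$ disjoint coloured models of $H$ for every $n$, but not infinitely many. The graph $H$ is connected and has one end, of degree one.*

*Proof.* Let $H_i$ be the grid with $w_i=2i^3+4$ rows and three columns. Colour the columns $a_i,c_i,b_i$ from left to right, all these colours being distinct. Form $H$ by joining the top right vertex of $H_i$ to the top left vertex of $H_{i+1}$, for all $i\ge1$.

*The graph $G$.* For each $n\ge1$, take $n$ disjoint copies of $H$, called *layer $n$*. Place disjoint rectangles $Z_1,Z_2,\dots$ in a row from left to right.

For each copy in layer $n$ and each $z\ge n$, draw its grid $H_{z+n}$ in $Z_z$, with the left column on the left side and the right column on the right side. Draw the copies of one layer disjointly. Arrange the layers as follows.

* On the left side of $Z_z$, the layers $1,\dots,z$ occupy disjoint intervals. Layer $z$ is on top, and the others keep their order from the right side of $Z_{z-1}$.
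* On the right side of $Z_z$, the layers appear in the reverse of their order on the left side.

Draw the edges between consecutive rectangles without crossings. Turn all crossings inside the rectangles into uncoloured vertices, and call the resulting plane graph $G^0$.

The undrawn part $H_1\cup\dots\cup H_{2n-1}$ of a copy in layer $n$ is its *stub*. It hangs on a vertex of $G^0$, and $G$ is $G^0$ together with all stubs. Since each new layer enters on top, $G^0$ stays planar if we add one vertex adjacent to all vertices that carry stubs. Layer $n$ gives $n$ disjoint coloured models of $H$.

*Rows stay in rectangles.* Consider any coloured model of $H$. Suppose the branch set of $v$ lies inside a stub. Delete from $H$ the vertex, if any, whose branch set contains the vertex on which this stub hangs. The component of $v$ is then modelled inside the stub. So it is finite and contains the top left vertex of $H_1$. This determines the stub, so there are only finitely many such $v$.

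Hence, for large $i$, the model of $H_i$ restricts to a model in $G^0$ by (B2). The grid $H_i$ is a subdivision of a 3-connected graph, and none of its faces contains three middle vertices. By the planarity noted above, at most two middle branch sets meet stubs.

Each other middle branch set contains a vertex of colour $c_i$ in some $Z_z$ with $z<i$. These rectangles together have at most $i^3$ vertices with a neighbour outside their own rectangle. So at least $w_i-2-i^3=w_i/2$ rows of $H_i$ are each modelled entirely inside one rectangle. Each such row gives a path in that rectangle from colour $a_i$ to colour $b_i$.

*Counting.* Suppose there are infinitely many disjoint coloured models. Say that $z$ *serves* $i$ if one of them has a row of $H_i$ inside $Z_z$. The layers are reversed across $Z_z$, so paths for different $i$ would cross. Thus each $z$ serves at most one $i$.

If $z$ serves $i$, then $z<i$, and $Z_z$ has $(i-z)w_i$ vertices of colour $a_i$. Any $N$ of the models use at least $Nw_i/2$ such vertices once $i$ is large. Hence
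$$f(i):=\sum_{z\text{ serves }i}(i-z)\longrightarrow\infty .$$

In particular, every $i\ge i_0$ is served, for some $i_0$. So for each $t$, fewer than $i_0$ of the numbers $z\le t$ serve an index greater than $t$. Summing over $t\le I$ gives $\sum_{i\le I}f(i)\le i_0I$ for all $I$. This contradicts $f(i)\to\infty$. ∎

**Proof that (4) implies (2), and of Theorem 3.** Suppose (2) fails. Number the colours. In both $H$ and $G$, hang two copies of $\Gamma_i$ on each vertex of colour $i$, obtaining $H^*$ and $G^*$. Then $G^*$ contains $n$ disjoint models of $H^*$ for every $n$.

Take any model of $H^*$ in $G^*$ and a vertex $v\in H$ of colour $i$. By Proposition 3.5, the union of the branch sets of $v$ and its two hung graphs meets two different hung copies of $\Gamma_i$. By (B2), these unions restrict to a coloured model of $H$ in $G$. So $H^*$ is not ubiquitous. The last assertion of Proposition 3.5 gives Theorem 3. ∎

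It remains to prove that (1) implies (4), and Theorem 2.

## 5. Societies

A *society* is a countable graph with a finite cyclic sequence of vertices, repetitions allowed. The entries of the sequence are its *legs*, and their vertices are its *terminals*.

We write $D\preceq D'$ if there are a model of $D$ in $D'$ and an injection of legs, preserving cyclic order, that sends each leg into the branch set of its vertex. Let $\mathsf X$ consist of two isolated vertices $u,v$ with legs $u,v,u,v$. A society $D$ is *cross-free* if $\mathsf X\not\preceq D$.

A society is *well-linked* if its legs are at distinct vert600ices and any two disjoint sets of $k$ terminals are joined by $k$ disjoint paths that meet no other terminal.

A *tiling* of $D$ expresses $D$ as an edge-disjoint union of finitely many societies, its *tiles*, each with its legs at distinct vertices. A vertex of a tile that lies in another tile, or is a terminal of $D$, must be a terminal of that tile. A tiling also includes a drawing in a disc of the incidence graph between the tiles and their terminals. In this drawing:

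* the clockwise order around each tile is its cyclic order;
* the legs of $D$ are further edges running to the boundary, in clockwise order.

We repeatedly use the following observation.

**(P)** *If all tiles are cross-free, then disjoint paths between terminals of tiles can be traced as disjoint curves in the disc.*

In this language, the **Two Paths Theorem** ([18]; see also [11]) says that every finite cross-free society with legs at distinct vertices has a tiling whose tiles have at most three legs each.

**Lemma 5.1.** *Every cross-free society $D$ has a tiling by well-linked tiles $D'\preceq D$.*

*Proof.* We use induction on the number of legs.

Suppose two legs are at the same vertex $v$. Then no component of $D-v$ meets both intervals between these legs. Split $D$ at $v$ into two societies, each with one of these intervals and one further leg at $v$. Both are $\preceq D$, and induction applies. So assume that the legs are at distinct vertices.

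A *bisection* is a pair of disjoint intervals $I_1,I_2$ of terminals such that at most one terminal is omitted in each of the two gaps between them.

Suppose that for some bisection, after deleting the omitted terminals, a minimum $I_1$–$I_2$ separator $C$ has size less than both $|I_1|$ and $|I_2|$. Menger's theorem gives $|C|$ disjoint $I_1$–$I_2$ paths. They do not cross, so they order $C$. Split $D$ along $C$ and the omitted terminals. Give the $i$th side the legs $I_i$, the omitted terminals, and $C$ in the corresponding order. The paths show that both sides are $\preceq D$. Both have fewer legs than $D$, and their tilings combine.

So assume that each bisection is joined by $\min(|I_1|,|I_2|)$ disjoint paths avoiding its omitted terminals. We show that $D$ is then well-linked.

We may replace $D$ by a finite subgraph containing all these paths. Apply the Two Paths Theorem. Replace each tile by edges between those pairs of its terminals that it connects while avoiding its third terminal. This does not change which systems of disjoint paths between terminals exist. So assume that $D$ is drawn in a disc with its terminals on the boundary.

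If $D$ is not well-linked, Menger's theorem gives a partition $A,B,T$ of the terminals and a set $C$ of non-terminals such that $|C|<|A|,|B|$ and $C\cup T$ separates $A$ from $B$. Measure an arc of the boundary by the number of vertices of $A\cup B$ on it. The circumference is then $N\ge2|C|+2$.

Consider a simple curve between two boundary points that meets $D$ only in $T$ and in $c$ vertices of $C$. Its ends are at distance at most $c$ along the boundary. To see this, cut the curve where it touches the boundary, and apply the assumption on bisections to each part.

Let $F$ be a component of the incidence graph between $C\cup T$ and the faces of $D$, and let it contain $c_F$ vertices of $C$. Any three boundary points that $F$ touches are joined by a tree in $F$. So their pairwise distances sum to at most $2c_F+1<N$. Hence all boundary points touched by $F$ lie in an open half-circle, and therefore in an arc of length at most $c_F$.

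No curve through $C\cup T$ separates two vertices of $A\cup B$ that lie outside all these arcs. So those vertices are connected in $D-C-T$. Thus the arcs contain all of $A$ or all of $B$. But their total length is at most $|C|$, a contradiction. ∎

**Lemma 5.2.** *If the marked graphs in a class are wqo, then its well-linked cross-free societies are wqo by $\preceq$.*

*Proof.* Mark the terminals. A marked model of one such society in another gives an injection of terminals.

For four terminals $a,b,c,d$ in cyclic order, the source has disjoint paths realising each of the pairings $ab|cd$ and $bc|da$. So does the target. Hence $ac|bd$ is the crossing pairing in the target too. The injection therefore preserves or reverses cyclic order.

Any infinite sequence contains a chain of two such models. One of them, or their composite, preserves the order. ∎

## 6. Building minors in an end

By Corollary 3.3 and (Q1), the next theorem completes the proofs of Theorems 1 and 2.

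**Theorem 6.1.** *Let $H$ be a connected countable graph, and let $\mathcal M$ be one of the following classes:*

* *(a) the countable graphs;*
* *(b) the countable locally finite graphs, if $H$ is locally finite;*
* *(c) the finite graphs, if $H$ is locally finite with finitely many ends.*

*If the marked graphs in $\mathcal M$ with no $K_{\aleph_0}$ minor are wqo, then $H$ is ubiquitous.*

The plan is to cut a copy of $H$ into an initial part and pieces that can be rebuilt between any number of passing rays. Infinitely many copies can then be built side by side.

### Heights

A *copy* is a subgraph formed from a model of $H$ by taking a tree for each branch set and one edge for each edge of $H$. We take the trees countable, and finite when $H$ is locally finite. In the latter case a copy is locally finite and has as many ends as $H$.

Call a graph *rich* if it contains $n$ disjoint copies for every $n$. Suppose that $G$ is rich but does not contain infinitely many disjoint copies. We may take $G$ countable. It has no $K_{\aleph_0}$ minor.

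If every rich subgraph stayed rich after deleting some copy, we could find infinitely many disjoint copies. So we may assume that $G-K$ is not rich for any copy $K$.

For finite $S$, the graph $G-S$ is rich. Exactly one of its components, $C(S)$, contains a copy. Indeed, if two did, then neither one of them nor the rest of $G-S$ would be rich.

Call $v$ *dominating* if $v\in C(S)$ whenever $v\notin S$. No finite set separates two dominating vertices, so infinitely many of them would give a $K_{\aleph_0}$ minor. Hence they form a finite set $S$. Replacing $G$ by $C(S)$, we may assume that there are none.

We can now choose connected rich induced subgraphs
$$G=G_0\supseteq G_1\supseteq\cdots$$
with empty intersection, such that each $N(G_{n+1})$ is a finite subset of $G_n$. Indeed, if $G_n=C(S)$, enlarge $S$ by the $n$th vertex of $G$ and by sets witnessing that the vertices of $S$ are not dominating.

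The *height* of $v$ is the largest $n$ with $v\in G_n$. A subgraph is *bounded* if its heights are bounded. Every copy is unbounded, since otherwise its complement would be rich.

From now on, *ray* means a ray whose heights tend to infinity. Two rays of a subgraph $F$ belong to the same *end of $F$* if they have tails in the same component of $F\cap G_n$ for every $n$. Thus $G$ has one end in this sense. We use three standard facts.

* **(M1)** If $F$ is connected, then $F\cap G_n$ has finitely many unbounded components, and the rest of $F$ is bounded. This holds because $N(G_{n+1})$ is finite.
* **(M2)** If $F$ contains $k$ disjoint paths from a finite set $B$ to $G_n$ for every $n$, then it contains $k$ disjoint rays from $B$. This follows from König's lemma, applied to the finitely many ways in which the paths can connect the vertices of consecutive sets $N(G_n)$.
* **(M3)** Given two families of $k$ disjoint rays in one end of $F$, we can reroute the first family, disjointly and above any given height, onto tails of the second in some order. This follows from Menger's theorem; see [5].

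By (M2), every copy contains a ray. Fix rays $W_1,W_2,\dots$ as in (Q4), and put $\mathcal W_p=(W_1,\dots,W_p)$.

### Diagrams

A *diagram* is a countable graph with two finite sequences of vertices, its *inputs* and *outputs*. Reading the outputs from left to right, and then the inputs from right to left, gives a society. The diagram is a *splitting* of that society.

Diagrams are composed by identifying outputs with inputs in order. A *wire* is an isolated vertex that occurs once as an input and once as an output. Let $D^{a,b}$ be $D$ with $a$ wires added on the left and $b$ on the right.

Let $\mathcal P$ and $\mathcal Q$ each be a tuple of disjoint rays. A diagram $D$ *leads from $\mathcal P$ to $\mathcal Q$ above $n$* if there are

* a bounded model of $D$ in $G_n$,
* initial segments of the rays of $\mathcal P$, and
* tails in $G_n$ of the rays of $\mathcal Q$,

all pairwise disjoint, with the following adjacencies. The last vertex of the $i$th segment is adjacent to the branch set of the $i$th input. The first vertex of the $j$th tail is adjacent to the branch set of the $j$th output.

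Such realisations compose whenever the second one is sufficiently high.

Write $\mathcal P\sim\mathcal Q$ if the identity diagram leads from $\mathcal P$ to $\mathcal Q$ above every height. This relation is reflexive and transitive. By (M3), any two tuples of equal length are related after permuting one of them.

The relation is also symmetric. If $\mathcal P\sim\mathcal Q$, choose a permutation $\pi$ with $\mathcal Q\sim\pi\mathcal P$. Then $\mathcal P\sim\pi\mathcal P$, and taking powers of $\pi$ gives $\pi\mathcal P\sim\mathcal P$.

Call a tuple *standard* if it is equivalent to some $\mathcal W_p$. Every finite family of disjoint rays has a standard order. Sliding along rungs shows that subtuples of standard tuples are standard.

A diagram is *realisable* if it leads from $\mathcal W_p$ to $\mathcal W_q$, for the appropriate $p$ and $q$, above every height. Any fixed standard tuples may be used instead. A diagram $D$ is *free* if every $D^{a,b}$ is realisable. A society is *$d$-realisable* if it has a splitting $D$ with $D^{d,d}$ realisable.

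The rungs show that all one-vertex diagrams are free. So we can start, stop, merge, split and bend wires. In particular, if one splitting of a society is free then all are, and we call the society *free*. A society that is $d$-realisable for arbitrarily large $d$ is free, since it has finitely many splittings. Both freeness and $d$-realisability pass down along $\preceq$.

Sweeping a drawing with a horizontal line gives the following.

**(S)** *A society tiled by free societies is free. Suppose a graph is tiled by free societies in a locally finite drawing in $[0,1]\times[0,\infty)$, with its inputs on the bottom side. Then it is the composite of an infinite sequence of free diagrams.*

We call such an infinite composite *buildable*.

The society $\mathsf X$ is not free. Otherwise we could swap neighbouring wires at will. As rungs let us join neighbouring wires by edges, we could then build a $K_{\aleph_0}$ minor.

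**Lemma 6.2.** *There is $d\ge1$ such that $\mathsf X$ is not $d$-realisable and the following holds. Let $D_1,D_2,\dots$ be societies on subgraphs of $G$ that lie in $\mathcal M$. Suppose that every society that is $\preceq D_j$ for infinitely many $j$ is $d$-realisable. Then almost all $D_j$ are free.*

*Proof.* Let $\mathcal S$ be the class of well-linked cross-free societies on subgraphs of $G$ in $\mathcal M$. It is wqo by Lemma 5.2. So in any infinite sequence from $\mathcal S$, some term is $\preceq$ infinitely many others.

It follows that, for large $d$, every $d$-realisable member of $\mathcal S$ is free. Otherwise some non-free member would be $d$-realisable for arbitrarily large $d$. Choose such a $d$ for which $\mathsf X$ is not $d$-realisable.

By hypothesis, almost all $D_j$ are then cross-free. If infinitely many are not free, Lemma 5.1 and (S) give non-free members $D'_j\preceq D_j$ of $\mathcal S$ for infinitely many $j$. One of these is $\preceq$ infinitely many $D_j$. It is then $d$-realisable, and hence free, a contradiction. ∎

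Fix this $d$.

## 7. Rebuilding one end

Let $J\subseteq G$ be connected with exactly one end. Assume that its bounded subgraphs above some height lie in $\mathcal M$.

A *wall* at height $n$ is a finite connected subgraph of $J\cap G_n$ that meets every path of $J$ from height at most $n$ to a sufficiently large height. Walls exist for all $n$: connect the vertices of $N(G_{n+1})$ in the unbounded component of $J\cap G_n$.

Choose bounded connected vertex sets $A_1,A_2,\dots$ in $J$, with finite neighbourhoods $S_m=N_J(A_m)$, as follows. The set $A_m$ contains $A_{m-1}\cup S_{m-1}$ and all vertices of height at most $m$. Subject to this, $|S_m|$ is minimum.

Call $J$ *thick* if it contains arbitrarily many disjoint rays. In this case we also choose $A_m$ inclusion-maximal with the above properties. To see that this is possible, let $k=|S_m|$. Take $k+1$ disjoint rays, and $k+1$ disjoint high walls each meeting all of these rays. The neighbourhood of any candidate misses one ray and one wall, so the candidate avoids that wall. Hence the candidates are uniformly bounded, and Zorn's lemma applies.

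The *slab* $P_m$ consists of the edges with an end in $A_{m+1}$ and no end in $A_m$. By minimality and Menger's theorem, it contains $|S_m|$ disjoint $S_m$–$S_{m+1}$ paths. These paths combine to disjoint *base rays* covering all the sets $S_m$.

For a set $X$ of edges, let $\partial X$ be the set of vertices incident with an edge in $X$ and an edge outside $X$. Put $\lambda(X)=|\partial X|$.

**Proposition 7.1.** *Let $\mathcal L$ and $\mathcal R$ be $d$-tuples of rays disjoint from $J$. Suppose the base rays are linearly ordered so that $(\mathcal L,\mathcal Q,\mathcal R)$ is standard for every finite increasing tuple $\mathcal Q$ of base rays.*

*Then there is a bounded set $X\subseteq E(J)$, containing all edges below any prescribed height, with these properties:*

* *$\partial X$ is finite and is joined to tails of distinct base rays by disjoint paths outside $X$;*
* *the graph formed by $E(J)\setminus X$, with inputs $\partial X$ in the order of those rays, is buildable.*

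*Proof.* Order each $S_m$ by the base rays. Regard $P_m$ as a diagram with inputs $S_m$ and outputs $S_{m+1}$.

For a finite set $\mathcal Q$ of base rays, let $P(\mathcal Q,m,t)$ be $P_m\cup\dots\cup P_{t-1}$ with inputs $S_m\cap\bigcup\mathcal Q$ and outputs $S_t$. The hypothesis on $\mathcal L$ and $\mathcal R$, together with the pigeonhole principle, gives:

**(R)** *If $\mathcal Q$ is fixed and $D\preceq P(\mathcal Q,m,t)$ for arbitrarily large $m$ and suitable $t$, then $D$ is $d$-realisable.*

If $J$ is not thick, there are only finitely many base rays. Then almost all slabs are free, by (R) and Lemma 6.2, and we are done. So assume that $J$ is thick.

**Step 1: almost all slabs are cross-free.**

Let $P_m^*$ be $P_m$ with a new vertex $q$ joined to all of $S_m$. Give it the single input $q$ and the outputs $S_{m+1}$.

Fix a base ray $Q$ and an index $m'$ with $Q\cap S_{m'}\ne\emptyset$. For large $m$, a wall shows that one component of $J[A_m\setminus A_{m'}]$ contains $Q\cap S_{m'}$ and is adjacent to all of $S_m$. So $P_m^*\preceq P(\{Q\},m',m+1)$. By (R), $P_m^*$ is cross-free for large $m$.

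Fix such an $m$, and put $k=|S_m|$. For each $s\in S_m$, the maximality of $A_m$ gives $k+1$ disjoint paths in $P_m-s$ from $N(A_m\cup\{s\})$ to $S_{m+1}$.

Suppose $P_m$ contains a cross. Take a finite subgraph of $P_m^*$ containing this cross, all edges at $q$, the segments of the base rays, and all the path systems just described, with their edges to $s$. Tile it by the Two Paths Theorem.

Suppose a tile contains two edges $qs$ and $qs'$. If $s$ is not a terminal of the tile, then at least three of the $k+1$ paths for $s$ start in the tile. Each meets a terminal of the tile other than $q$, which is impossible. So the terminals of the tile are $q,s,s'$, and we can make $qs$ and $qs'$ into separate tiles.

We may thus assume that each tile has at most one edge at $q$. Split $q$ into $k$ leaves along the boundary of the disc. By (P), the base rays force these leaves to appear in the order of $S_m$. Now the cross contradicts (P).

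**Step 2: atoms and pieces.**

Choose $m_0$ so large that the slabs from $P_{m_0}$ on are cross-free, lie above the prescribed height, and have all their finite unions in $\mathcal M$. Let $J'$ be their union. From now on, $\partial$ and $\lambda$ are computed in $J'$.

Tile each of these slabs by Lemma 5.1. Call the tiles, viewed as edge sets, *atoms*. Stacking the drawings gives a locally finite drawing $\Pi$ in a half-strip, to which (P) applies.

Call an edge set $Z$ *well-linked* if it is well-linked with terminals $\partial Z$. All atoms are well-linked. By Menger's theorem, $Z$ is well-linked if and only if every bipartition of $Z$ has a side $Z'$ with $\lambda(Z')\ge\lambda(Z)$. As $\lambda$ is symmetric and submodular, we obtain:

**(U)** *If $Z$ is well-linked, then every edge set $X$ satisfies $\lambda(X\cup Z)\le\lambda(X)$ or $\lambda(X\setminus Z)\le\lambda(X)$.*

Call a bounded set $Z$ *linked* if $\lambda(X)\ge\lambda(Z)$ for all bounded $X\supseteq Z$. By Menger's theorem, $\partial Z$ is then joined to every sufficiently late $S_t$ by disjoint paths that otherwise avoid $V(Z)$. These paths extend along base rays.

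Let $Y$ be a finite union of atoms. Take the part of $\Pi$ formed by these atoms and their terminals, and delete $\partial Y$. The atoms in any one remaining component form a *piece* of $Y$. Contract this component in $\Pi$ and discard loops and parallel edges. This gives a cyclic order on the boundary of the piece, which makes the piece a society.

A piece is *good* if it is free and has the following property: any three of its terminals are joined to $S_m\cup S_t$, for some $m<t$, by disjoint paths that otherwise avoid it. Here the piece and the paths must lie in $P_m\cup\dots\cup P_{t-1}$. By (P), any such paths display the cyclic order of the three terminals.

**Step 3: a criterion for good pieces.**

*Let $Y_1,Y_2,\dots$ be disjoint finite unions of atoms. Suppose that for each $b$ there is $n_0$ with the following property for almost all $j$. From every $B\subseteq\partial Y_j$ with $|B|\le b$ there are $|B|$ disjoint paths, otherwise avoiding $V(Y_j)$, each of which is a ray or ends at height at most $n_0$. Then, for almost all $j$, all pieces of $Y_j$ are good.*

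The least height in $Y_j$ tends to infinity, since each slab has finitely many atoms. Fix $b$ and a set $\mathcal Q$ of $b$ base rays. Fix a large $m$, so that $S_m$ meets all rays of $\mathcal Q$ and lies above height $n_0$. Fix $b$ disjoint walls above $S_m$. Let $j$ be large, and then let $t$ be large.

Given $B$, consider $P_m\cup\dots\cup P_{t-1}$ with $V(Y_j)\setminus B$ deleted. A set of fewer than $|B|$ vertices misses one of the given paths from $B$, one wall, and one ray of $\mathcal Q$. That path reaches $S_t$ or the wall before it reaches $S_m$. The wall is joined to $S_m$ along that ray.

So, by Menger's theorem, $B$ is joined by disjoint paths in this graph to terminals of $P(\mathcal Q,m,t)$. By (P), these paths preserve cyclic order when $B$ belongs to a single piece.

Hence every society with at most $b$ legs that is $\preceq$ a piece of $Y_j$ is $\preceq P(\mathcal Q,m,t)$. Now (R) and Lemma 6.2 show that almost all pieces are free. The case $b=3$ gives the other condition for being good.

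**Step 4: $J'$ can be partitioned into pieces, almost all of them good.**

The sets $X_t=P_{m_0}\cup\dots\cup P_{t-1}$ are linked. Recursively choose a partition $\mathcal Z_t$ of $X_t$ into well-linked unions of atoms, such that every part of $\mathcal Z_{t-1}$ lies in a part of $\mathcal Z_t$. Choose it with as few parts as possible.

Every $Z\in\mathcal Z_t$ is linked. To see this, choose a bounded $Z'\supseteq Z$ minimising $\lambda$. By submodularity we may take $Z'\subseteq X_t$, and by (U) we may take $Z'$ to be a union of parts. Every bipartition of $Z'$ has a side $A$ with $\lambda(A\cap Z)\ge\lambda(Z)$, and then
$$\lambda(A)\ge\lambda(A\cup Z)\ge\lambda(Z').$$
So $Z'$ is well-linked, and the choice of $\mathcal Z_t$ gives $Z'=Z$.

Call two atoms equivalent if they eventually lie in the same part. Fix an equivalence class, and let $Z_t\in\mathcal Z_t$ be the part containing one fixed atom of it. The sets $Z_t$ increase and exhaust the class, and $\lambda(Z_t)$ is non-decreasing.

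We verify the hypothesis of Step 3 for $Y_t=Z_{t+1}\setminus Z_t$. Let $B\subseteq\partial Y_t$ with $|B|\le b$. The vertices of $B\cap\partial Z_{t+1}$ have disjoint rays outside $Z_{t+1}$. The remaining vertices form a set $B'\subseteq\partial Z_t$. It suffices to join $B'$ to a height independent of $t$ by disjoint paths in
$$F=Z_t-(\partial Z_t\setminus B').$$

Choose $r$ such that either $\lambda(Z_t)$ is constant for $t\ge r$, or $\lambda(Z_r)\ge7b$. Let $n_0$ exceed all heights in $Z_r$. Since $Z_r$ is linked, $Z_t$ contains $\lambda(Z_r)$ disjoint $\partial Z_r$–$\partial Z_t$ paths. In the constant case, these include the paths we need.

In the other case, suppose a set $C$ with $|C|<|B'|$ separates $B'$ from the heights at most $n_0$ in $F$. For $v\in B'\setminus C$, let $F_v$ be its component in $F-C$.

At least $5b$ of our paths avoid $C\cup B'$. These paths avoid every $F_v$. Let $T$ be the set of their ends in $\partial Z_t$. As $Z_t$ is well-linked, all but fewer than $b$ vertices of $T$ have a neighbour in some $F_v$. So one $F_v$ has four neighbours in $T$. By the choice of $n_0$, none of these lies in $Z_r$.

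The corresponding four paths, without their ends, can be connected inside $Z_r$. This gives a second connected set, disjoint from $F_v$ and adjacent to the same four vertices. These vertices also have disjoint paths outside $Z_t$ to some late set $S_{t'}$. We obtain two disjoint paths whose ends alternate on $S_{t'}$, contrary to (P).

Thus Step 3 applies. For each class, choose $t$ so that all pieces of $Y_t,Y_{t+1},\dots$ are good. The remaining sets $Z_t$, one for each class, are disjoint and linked. So Step 3 applies to them as well, which proves Step 4.

**Step 5: choosing $X$.**

Take $t$ such that $X_t$ contains all pieces from Step 4 that are not good. Let $X'$ be the union of the pieces that share an edge with $X_t$.

Among the bounded sets containing $X'$, choose $X''$ minimising $\lambda$. By (U), we may choose it to be a union of atoms. Subject to this, let it have as few atoms as possible. Then $X''$ is linked. By Menger's theorem, $\partial X''$ is also joined to $\partial X'$ by disjoint paths inside $X''\setminus X'$.

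Let $Y$ be a piece outside $X'$, and put $Y'=Y\setminus X''$. Every vertex of $\partial Y'\setminus\partial Y$ lies in $\partial X''$. Follow its path until it first meets $\partial Y$. Together with trivial paths, this joins $\partial Y'$ to $\partial Y$ by disjoint paths in $Y$ that otherwise avoid $Y'$.

For each piece of $Y'$, these paths preserve cyclic order. Indeed, we can extend any three of them by the paths that witness that $Y$ is good, and apply (P). So every piece of $Y'$ is $\preceq Y$, and hence free. Thus $J'\setminus X''$ is partitioned into free pieces.

Add a vertex at the bottom of $\Pi$, adjacent to $S_{m_0}$. Together with the part of $\Pi$ belonging to $X''$, minus $\partial X''$, it forms a connected graph. For $X'$ in place of $X''$ this holds because $A_t$ is connected. It then holds for $X''$ by minimality.

Contract this connected graph to the bottom side, and contract all the free pieces. We obtain a drawing as in (S), with inputs $\partial X''$. By (P), their order is the order in which disjoint paths outside $X''$ join them to the base rays. So $X=X''\cup(E(J)\setminus E(J'))$ is as required. ∎

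## 8. Adding a new copy

**Lemma 8.1.** *For all $N,n\ge0$ there is a graph $K^+\ge H$ that is obtained from a subgraph, its core, by attaching finitely many disjoint buildable graphs along their inputs. Moreover, the following diagram leads from $\mathcal W_N$ to a standard tuple above $n$.*

*It consists of the core and $N$ wires, and the wires are its only inputs. Its outputs form consecutive groups: the $N$ wires in their original order, and the input sequence of each buildable graph. These groups occur in some order.*

*Proof.* Put $N'=2N+2d$. There are only finitely many edgeless diagrams with at most $N'+2$ inputs and at most $N'+2$ outputs in which every vertex is a terminal. Call these *short*. Realise each realisable short diagram above $n$. Choose $n_1>n$ so large that:

* each of these realisations can be followed by any realisation above $n_1$;
* no other short diagram leads between tuples $\mathcal W_p,\mathcal W_q$ above $n_1$.

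**Step 1: rays that avoid many copies.**

Choose tails of $W_1,\dots,W_{N'}$ in $G_{n_1}$. Choose $N'^2+2d+1$ disjoint copies in $G_{n_1}$ that avoid the complementary initial segments. Follow each tail until it has met $N'$ copies, or forever if it never does. Let $F$ be the union of these segments and the copies they meet.

A set of fewer than $N'$ vertices misses one segment. If that segment is finite, the set also misses one of the copies it meets. So, by Menger's theorem and (M2), $F$ contains $N'$ disjoint rays from the first vertices of the tails.

Add the initial segments back, and call the resulting rays $\mathcal O$. They avoid $2d+1$ of the copies. We keep only these copies.

**Step 2: rays on both sides of one copy.**

We find one copy $K$, and $d$-tuples $\mathcal L,\mathcal R$ that together use one ray from each of the other copies, with the following property.

**(D)** *For every finite family $\mathcal Q$ of disjoint rays in $K$, the family $\mathcal O\cup\mathcal L\cup\mathcal Q\cup\mathcal R$ has a standard order that induces the given orders on $\mathcal L$ and $\mathcal R$ and has $\mathcal L<\mathcal Q<\mathcal R$.*

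Fix a normal spanning tree of each copy. It has a rooted ray in every end of the copy [9]. The union of its rooted rays has only finitely many vertices below any given height, because the sets $N(G_k)$ are finite. So the choices $(K,\mathcal L,\mathcal R)$ that use only these rooted rays form a compact space.

Let $\mathcal P$ be a finite family of disjoint rays in the copies, with at least one ray in each copy. Let $\Phi(\mathcal P)$ be the set of choices that satisfy (D) when $\mathcal Q$ is the set of rays of $\mathcal P$ in $K$.

*$\Phi(\mathcal P)$ is non-empty.* Order $\mathcal O\cup\mathcal P$ standardly. Take the first rays of the first $d$ copies that appear from the left. Take the last rays of the first $d$ other copies that appear from the right. Let $K$ be the remaining copy. Discard the unused rays. By (M3), we can replace each of the $2d$ chosen rays by the equivalent rooted ray in its copy.

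*$\Phi(\mathcal P)$ is closed.* If rooted rays converge, then they eventually branch off from their limit, and stay, above any given height. So a limit of standard tuples is standard.

*The sets $\Phi(\mathcal P)$ have the finite intersection property.* If $\mathcal P'$ has at least as many rays as $\mathcal P$ in each end of each copy, then $\Phi(\mathcal P')\subseteq\Phi(\mathcal P)$ by (M3). Any two families have such a common upper bound.

Compactness now gives (D).

**Step 3: reducing to finitely many ends.**

Let $G'$ be $G$ minus the rays in $\mathcal O\cup\mathcal L\cup\mathcal R$. We claim that $G'$ has finitely many ends.

Otherwise, infinitely many rays from distinct ends of $G'$ each have arbitrarily high paths through $G'$ to the same deleted ray. Any finitely many of these rays eventually lie in distinct components of $G'\cap G_k$. So we can join them pairwise, one pair after another, through ever higher segments of that deleted ray. This gives a $K_{\aleph_0}$ minor, a contradiction.

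Consider each end of $G'$ that contains infinitely many ends of $K$. For every $k\ge n_1$, add to $K$ a finite connected subgraph of $G'\cap G_k$ joining those components of $K\cap G_k$ that have a ray in this end. Call the result $K^+$.

The number of unbounded components of $K^+\cap G_k$ is bounded independently of $k$. So $K^+$ has finitely many ends. It is locally finite if $K$ is. In case (c), $K^+=K$.

Property (D) also holds for $K^+$. In an end of $G'$ where we added subgraphs, $K$ has arbitrarily many disjoint rays, so (M3) applies. In any other end, each ray of $K^+$ has a tail in $K$.

Choose $k$ so large that each unbounded component $J$ of $K^+\cap G_k$ has exactly one end. High bounded subgraphs of $J$ lie in $\mathcal M$. In case (c), this is because $K$ is locally finite and has only finitely many ends in the usual sense.

Choose base rays in each $J$. By (D) and König's lemma, we can linearly order all base rays together with $\mathcal O\cup\mathcal L\cup\mathcal R$ so that every finite subfamily is standard and all base rays lie between $\mathcal L$ and $\mathcal R$. Proposition 7.1 now splits $K^+$ into a bounded core and one buildable graph for each $J$.

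**Step 4: the order of the outputs.**

The base rays of each $J$ are consecutive. Suppose instead that another ray lay between two of them. A high path in $J$ joining those two would then show that $\mathsf X$ is $d$-realisable, using $\mathcal L$ and $\mathcal R$.

The order of $\mathcal O$ is a permutation $\pi$ of its original order. The diagram $\pi$ is short and is realised above $n_1$, so it is realisable. Hence so is its power $\pi^{-1}$.

Consider the middle $2N$ rays of $\mathcal O$. We claim that at most one gap between consecutive ones contains base rays. Otherwise, join base rays from two different gaps by a path in $K^+$. Together with $\mathcal O$, this realises a short diagram above $n_1$, which is therefore realisable. Precede it by $\pi^{-1}$ and discard superfluous wires. This shows that $\mathsf X$ is $d$-realisable, a contradiction.

So some $N$ rays of $\mathcal O$ have no base ray between them. Take the short diagram that adds $N'-N$ new wires, places the $N$ given wires in the positions of these rays, and then applies $\pi^{-1}$. It is realisable. Follow its fixed realisation by $\mathcal O$ and the core. Finally, stop the superfluous wires. This gives the required diagram. ∎

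**Proof of Theorem 6.1.** We build infinitely many disjoint models of $H$ simultaneously.

At each stage we have finitely many bounded partial models. Each consists of a core and finite initial parts of its buildable graphs. Their outputs are attached to tails of $W_1,\dots,W_N$, and the outputs of each buildable graph are consecutive and in order.

We use two operations, each performed above everything built so far:

* start a new model, using Lemma 8.1;
* extend one buildable graph by its next free diagram, letting all other wires pass on either side.

Both operations preserve this situation. Perform the first infinitely often, and the second infinitely often for each buildable graph that has been started. In the limit we obtain infinitely many disjoint models of graphs $K^+\ge H$. This contradicts the choice of $G$. ∎
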